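\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{defn}{Definition}
\def\pf{\noindent{\bf Proof :} }
\def\eproof{\hfill$\Box$\medskip}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\H{\mathbb H}\def\K{\mathcal K}

\title{The Classification of 3-Manifolds and Enumeration of Links
in Exponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the homeomorphism problem for closed oriented 3-manifolds with $t$
tetrahedra in time $2^{O(t)}$. We cut a manifold into geometric pieces,
identify each piece, and recompose. It follows that the table of prime knots
and links up to $n$ crossings, free of repetitions, can be produced in time
polynomial in its length.
\end{abstract}

\section{Introduction}

A table of knots is made in two steps. One lists the diagrams up to a given
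number of crossings, and one strikes out the repetitions. In this paper we show
that the second step, like the first, takes only singly exponential time. We
deduce this from the corresponding statement for all closed oriented
3-manifolds.

\begin{thm}\label{main}
There is a deterministic algorithm which, given two closed oriented 3-manifolds
triangulated with at most $t$ tetrahedra, decides in time $2^{O(t)}$ whether
there is an orientation preserving homeomorphism between them.
\end{thm}

\begin{thm}\label{table}
Equivalence of two link diagrams with at most $n$ crossings and components can
be decided in time $2^{O(n)}$. The prime knots and links of crossing number at
most $n$ can be listed, each exactly once and with a minimal diagram, in time
$2^{O(n)}$.
\end{thm}

The list has exponentially many entries \cite{ES}, so the last bound is optimal
up to the constant in the exponent.

The first step goes back to Kirkman, Tait and Little, and was reorganized by
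Conway \cite{C}. Bridgeman \cite{B} generates link projections from atoroidal
pieces, which come from the torus decomposition of an associated orbifold.
The second step is decidable by work of Haken, Hemion and Matveev \cite{Ma},
and Coward and Lackenby \cite{CL} bound it by a tower of exponentials whose
height grows with $n$. For closed oriented 3-manifolds Kuperberg \cite{Ku}
obtained a tower of bounded but unspecified height, and asked how low it could
be made. For closed hyperbolic manifolds Scull \cite{S} obtained
$2^{2^{t^{O(t)}}}$. Singly exponential bounds are known for recognizing the
unknot \cite{HLP}, any one fixed link \cite{L2}, elliptic manifolds \cite{LS}
and Seifert fibred spaces with boundary \cite{J2}. Theorem \ref{main} answers
Kuperberg's question with a tower of height one. The constants are enormous,
and we do not treat non-orientable manifolds.

We find the whole torus decomposition at once, by showing that it is contained
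in every normal surface with the right set of disc types. This rests on work of
Jaco and Oertel \cite{JO} and Tollefson \cite{T}. As in \cite{Mn,Ku,S},
hyperbolic structures are found by solving polynomial equations and
straightening simplices. We then recover the short elements of the group by a
procedure modelled on Stallings' folding of graphs \cite{St}. The same procedure
identifies small Seifert spaces. To bound its running time we use heights of
algebraic numbers, and a linear algebra estimate in the spirit of White's
diameter bound \cite{W} and Bulitko's lemma on word equations. We use
geometrization, Mostow--Prasad rigidity, the JSJ theorem and the classification
of Seifert fibred spaces freely; see \cite{H,Ka,Sc}.

A quantity is {\em moderate} if it is at most $2^{O(t)}$, and a computation is
{\em fast} if its running time is moderate. All implied constants are absolute.
When we try moderately many possibilities, knowing that the right one is fast,
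we abandon any that overruns the bound. We often pass to a new triangulation
with $O(t)$ tetrahedra, but such steps are nested only boundedly often.
Triangulations are made simplicial by subdividing. Homeomorphisms preserve
orientation.

\section{Decomposition}

\subsection*{Spheres and Discs}

Jaco and Rubinstein \cite{JR} crush a triangulation along a normal sphere or
disc that is not a vertex link. If there is such a surface, one is found among
the moderately many vertex solutions of the normal equations, and crushing
lowers the number of tetrahedra. By \cite{Bu}, its effect on a compact
orientable manifold is to undo connected sums, cut along discs, cap boundary
spheres, and discard copies of $B^3$, $S^3$, $\R P^3$, $S^2\times S^1$ and
$L(3,1)$. It is carried out by moves on an explicit oriented cell complex. A
discarded $L(3,1)$ consists of a single cell, so we can record its orientation.
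The summands $\R P^3$ and $S^2\times S^1$ are amphichiral and are counted by
homology.

Crushing for as long as possible gives two fast algorithms. One finds the
oriented prime summands of a closed manifold, together perhaps with some copies
of $S^3$. The other decides whether a boundary torus is incompressible, since
exactly the incompressible ones survive.

\begin{defn}
A compact connected oriented 3-manifold is {\em admissible} if it is irreducible
and its boundary is empty or consists of incompressible tori.
\end{defn}

We write $\K$ for the twisted $I$-bundle over the Klein bottle, and $X|F$ for
$X$ cut open along $F$.

\subsection*{Test Surfaces}

The {\em support} of a normal surface is the set of its disc types. There are
moderately many supports. For each support $\sigma$, linear programming and
Cramer's rule give a normal surface $S_\sigma$ with exactly this support and
moderate coordinates. We take the coordinates even, so that $S_\sigma$ is
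two-sided. Its components are called {\em test surfaces}.

We use the following theorem of Tollefson \cite[Theorem 4.2]{T}; see also
\cite{DGR}. Here spheres and discs do not count as incompressible.

\begin{quote}
Let $X$ be admissible. Let $F$ be a two-sided, incompressible,
$\partial$-incompressible normal surface that has least weight in its isotopy
class. Then every two-sided normal surface whose support is contained in that
of $F$ has the same properties.
\end{quote}

Suppose that $F$ consists of tori and annuli, and that the support of $S$ is
contained in that of $F$. Then $S$ is a summand of a multiple of $F$, and no
summand has a component of positive Euler characteristic. Hence every component
of $S$ has Euler characteristic zero.

The next lemma is a form of Lackenby's treatment of parallelity bundles
\cite{L1}.

\begin{lemma}\label{cut}
Let $F$ be a two-sided normal annulus, or a union of $O(t)$ two-sided normal
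tori, with moderate coordinates. There is a fast algorithm which triangulates
$X|F$ with $O(t)$ tetrahedra and keeps track of the first homology of the
boundary.
\end{lemma}

\pf $F$ cuts the tetrahedra into moderately many cells. Call a cell a {\em slab}
if it lies between two consecutive parallel discs. There are $O(t)$ other cells,
each with boundedly many faces. A slab is a polygon times an interval. Gluing
these polygons whenever two slabs share a face gives a compact surface $\Sigma$,
and the slabs form an $I$-bundle over $\Sigma$.

Mark the vertices of $\Sigma$ whose fibre lies on a cell that is not a slab.
Add a mark to each boundary circle that has none; such a circle corresponds to
an annulus in $\partial X$ between curves of $\partial F$. There are $O(t)$
marks, and the bundle is embedded away from the marked fibres. Its horizontal
boundary lies in two copies of $F$, so $\Sigma$ has $O(t)$ components, each of
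bounded genus.

Merge the polygons of each component into one disc by deleting the edges dual to
a spanning tree. Prune unmarked vertices of valence one and suppress those of
valence two. By Euler's formula $O(t)$ cells remain. The bundle over these,
together with the cells that are not slabs, is a cell structure on $X|F$ with
$O(t)$ incidences, which we subdivide. Every new boundary edge is an explicit
path in the old cells, so homology classes can be carried across. \eproof

\subsection*{Annuli}

Let $T$ be a boundary torus of an admissible $X$ other than $T^2\times I$ and
$\K$. By the JSJ theorem an essential annulus meets $T$ exactly when the piece
containing $T$ is Seifert fibred, and its slope is then that of the fibre. In
$\K$ there are two slopes of essential annuli, the fibres of its two fibrations.

\begin{lemma}\label{annuli}
For admissible $X$ there are fast algorithms to recognize $T^2\times I$ and $\K$
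and, unless $X=T^2\times I$, to find the slopes of essential annuli on each
boundary torus.
\end{lemma}

\pf Suppose an essential annulus meets $T$, and let $\sigma$ be the support of a
least weight representative. Then $S_\sigma$ meets $T$, so by Tollefson's
theorem some test surface is an essential annulus meeting $T$.

An annulus with essential boundary curves is inessential exactly when it cuts
off a solid torus in which it is longitudinal. We check this by Lemma \ref{cut},
the test for a compressible boundary, and homology. Similarly $X=T^2\times I$
exactly when some test annulus joins two different boundary tori and cuts $X$
into a solid torus in which it is longitudinal. Finally $X=\K$ exactly when
$\partial X$ is connected and one of the moderately many double covers is
$T^2\times I$. The two slopes are then the eigendirections of the covering
involution on homology. \eproof

\subsection*{Tori}

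If a closed admissible manifold contains an incompressible torus, then by
Tollefson's theorem it contains an incompressible test torus $J$, which we can
find. Call the manifold {\em exceptional} if each component of $X|J$ is
$T^2\times I$ or $\K$. This happens exactly when $\pi_1X$ is virtually solvable,
so it does not depend on $J$.

Now let $X$ be admissible and not exceptional. Call an essential torus $J$
{\em matched} if some slope on $J$ is the slope of essential annuli of $X|J$ on
both sides of $J$. An essential torus is isotopic either to a JSJ torus or to a
vertical torus inside a Seifert piece. The second kind is matched. The first is
not, because fibrations do not agree across a JSJ torus. So Lemmas \ref{cut} and
\ref{annuli} decide whether a test torus is a JSJ torus.

\begin{lemma}\label{face}
Let $\sigma$ be the support of a least weight normal representative of the JSJ
family. Then every JSJ torus is isotopic to a component of $S_\sigma$.
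\end{lemma}

\pf All normal surfaces with support in $\sigma$ lie in one $I$-fibred
neighbourhood of a branched surface, transverse to the fibres. Along a curve
where two of them cross, exactly one way of cutting and rejoining preserves
transversality. This is the regular exchange, and performing it on every curve
gives the normal sum. By Tollefson's theorem, applied to doubles, all these
surfaces consist of $\pi_1$-injective tori and Klein bottles.

Let $J$ be a component of the least weight family. For large $m$ the surface
$F=mS_\sigma$ has $J$ as a summand. Among all expressions $F=A+B$ with $A$
isotopic to $J$, choose one with the fewest curves in $A\cap B$. It suffices to
show that there are none.

Suppose some curve is null-homotopic. Take an innermost disc $D_B\subset B$, and
let $D_A\subset A$ be the disc with the same boundary. The regular exchange does
not join $D_A$ to $D_B$, as that would give a normal sphere with support in
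$\sigma$. So $A'=(A-D_A)\cup D_B$ is normal, and by irreducibility it is
isotopic to $A$. Make $(B-D_B)\cup D_A$ into an embedded surface $B'$ by regular
exchanges on its double curves. Then $F=A'+B'$ with fewer curves, a
contradiction.

So the curves are essential, and have one slope on $A$. They cut $B$ into closed
components, annuli and M\"obius bands. The frontier of a M\"obius band in $X|A$
is an essential annulus. Since $A$ is not matched, some annular piece $B_0$ is
parallel to an annulus $A_0\subset A$. Taking it innermost, the solid torus $W$
between them has interior disjoint from $A\cup B$. At each of the two curves of
$\partial B_0$ the regular exchange may or may not join $A_0$ to $B_0$.

{\bf Case 1:} It joins them at both. Then $\partial W$ is a compressible normal
torus with support in $\sigma$, which is impossible.

{\bf Case 2:} It joins them at neither. Then swapping $A_0$ and $B_0$ gives an
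expression with fewer curves.

{\bf Case 3:} It joins them at one. Perform the irregular exchange at the other,
and regular exchanges everywhere else. The result is $\partial W$ together with
a surface $F'$ obtained by pushing $F$ across $W$. Their weights add up to that
of $F$. Now $F$ has least weight, so $\partial W$ misses the 1-skeleton. But an
irregular exchange produces an arc in some face with both ends on one edge, as
one sees at the irregular crossing nearest that edge. This arc belongs to $F'$,
so an isotopy lowers the weight of $F'$, a contradiction. \eproof

Each $S_\sigma$ has only $O(t)$ components up to normal isotopy, since each
class has a member bordering a cell that is not a slab. We may therefore try all
subfamilies of all the $S_\sigma$. Among those which consist of JSJ tori and cut
off no $T^2\times I$, a largest one is the JSJ family. A piece with boundary is
Seifert fibred if it has an essential annulus, and is hyperbolic otherwise. Thus
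{\em there is a fast algorithm which finds the JSJ pieces, triangulates them
with $O(t)$ tetrahedra, gives the gluing maps on homology, and tells which
pieces with boundary are hyperbolic.}

\section{Structure of Seifert Pieces}

Let $X$ be an admissible Seifert fibred space with boundary tori
$T_1,\dots,T_k$, $k\ge1$, other than $T^2\times I$ and $\K$. Its fibration is
unique, and Lemma \ref{annuli} gives the fibre classes
$\pm\phi_i\in H_1(T_i)$.

Let $w:\pi_1X\to\{\pm1\}$ be the orientation character of the base. Conjugation
by $g$ sends the fibre to its $w(g)$-th power. So $w$ is the only sign
character, trivial on the boundary, for which the fibre is non-zero in the
twisted homology $H_1(X;\Q_w)$. We find it by trying them all. Choose signs so
that all the $\phi_i$ give one class $\phi$ in this group. For classes
$s_i\in H_1(T_i;\Q)$ with $s_i\cdot\phi_i=1$, the relative Euler number
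$e\in\Q$ is given by
$$s_1+\dots+s_k=e\,\phi .$$

We use the classification of Seifert spaces in the following form. A bijection
between the boundary tori of two such spaces, with orientation preserving
isomorphisms of their first homology groups, comes from a homeomorphism exactly
when
\begin{itemize}
\item the base surfaces agree, and so do the invariants
$\beta/\alpha\in\Q/\Z$ of the singular fibres;
\item fibres go to fibres up to sign, with a common sign if the base is
orientable;
\item the Euler numbers relative to corresponding classes $s_i$ agree.
\end{itemize}

\begin{lemma}\label{seifert}
There is a fast algorithm to compute these data.
\end{lemma}

\pf The group $H_1(X;\Z)/\langle\phi_1\rangle$ is
$\Z^r\oplus\bigoplus\Z/\alpha_j$, where the $\alpha_j$ are the multiplicities.
The base surface is determined by $r$, $k$ and $w$. It remains to find the
$\beta_j/\alpha_j$.

Jackson \cite{J1} proves that there is a universal $m$ such that the singular
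fibres of multiplicity at least three are isotopic to disjoint edge loops in the
$m$-th barycentric subdivision of any triangulation of $X$. We try each of the
moderately many links $\Lambda$ in this subdivision whose components have $w=1$
and are non-zero in $H_1(X;\Q_w)$. Add a collar to $X$ and let $X'$ be the
exterior of $\Lambda$. No component of $\Lambda$ lies in a ball, so $X'$ is
admissible.

Accept $\Lambda$ if $X'$ is Seifert fibred, no meridian of $\Lambda$ is a fibre,
and the torsion of $H_1(X')$ modulo the fibre is killed by 2. These conditions
can be checked by Section 2, and Jackson's link satisfies them. For an accepted
link the fibration extends to the fibration of $X$. The meridians give the
invariants of the fibres in $\Lambda$. All other singular fibres have invariant
$1/2$, and the torsion counts them. \eproof

\section{Folding}

\subsection*{Representations}

Fix a maximal tree in the 1-skeleton of $X$. The other edges generate
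$\pi=\pi_1X$, and the triangles give the relations. Homomorphisms from $\pi$ to
$SL_2(\C)$ or $U(2)$ are the real solutions of $O(t)$ equations of bounded
degree in $O(t)$ unknowns. For $PSL_2(\R)$ we have one such system for each
choice of signs in the relations. If $X$ has boundary, choose simple edge loops
$\mu_i,\lambda_i$ forming a basis on each torus, and require their traces to be
$\pm2$. With unknowns for the partial products, the system still has size $O(t)$
and bounded degree.

By \cite[Theorem 13.22]{BPR}, applied to the sum of the squares of the
equations, there is a fast algorithm which finds a point in every connected
component of the solution set. We call these moderately many representations
{\em candidates}. Each has entries of moderate height in a number field of
moderate degree. Height means absolute logarithmic Weil height. Exact arithmetic
and comparison of such numbers are fast, and $|\log|x||$ is moderate for each
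non-zero one.

We consider three cases, and in each we single out {\em geometric}
representations.
\begin{itemize}
\item[(a)] $X$ is closed hyperbolic, and $\rho$ is a lift of the holonomy to
$SL_2(\C)$.
\item[(b)] $X$ has boundary and hyperbolic interior, and $\rho$ is as in (a).
\item[(c)] $X$ is closed and fibres over a hyperbolic orbifold
$S^2(\alpha_1,\alpha_2,\alpha_3)$, and $\rho$ is the quotient map to the
triangle group in $PSL_2(\R)$.
\end{itemize}
In each case the conjugacy class of $\rho$ is connected, closed by
irreducibility, and open in the solution set by local rigidity (for (a) and (b)
see \cite[Chapter 8]{Ka}). So some candidate is geometric, though we do not yet
know which. Until the last subsection of this section, $\rho$ is a geometric
candidate. Put $G=\pi$ and $d=3$ in cases (a) and (b), and $G=\rho(\pi)$ and
$d=2$ in case (c). Let $\hat X$ be the cover of $X$ with group $G$, and fix a
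lift of the tree.

\subsection*{Cusps}

Suppose we are in case (b). For each cusp point $\xi$ let $H_\xi$ be the
horoball on whose boundary the shortest parabolic translation has length one. By
Shimizu's lemma these have disjoint interiors. {\em Coordinates at $\xi$} are
upper half-space coordinates in which $H_\xi$ is the set of points of altitude
at least 1. The {\em depth} of a point of $H_\xi$ is the logarithm of its
altitude. Other points, and all points in cases (a) and (c), have depth zero.

Join the interior vertices of $X$ to the boundary by a forest of edges, with one
boundary vertex in each tree. Each vertex $v$ of $\hat X$ is then joined to one
boundary plane, and we let $p(v)$ be the cusp point of that plane. The set
$V_\xi=p^{-1}(\xi)$ is connected by edges and has $O(t)$ orbits under the
stabilizer of $\xi$.

The bound on heights alone would allow geodesics between neighbouring cusp
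points to reach exponential depth. We show that they reach only linear depth.

\begin{lemma}\label{linear}
Let $A$ be a matrix with $N$ columns and entries $0,\pm1$. Suppose each row has
at most three non-zero entries, and at most $s$ rows have three. Then each $b$
in the image of $A$ is $Ax$ for some $x$ with
$\|x\|_\infty\le2^{O(s+1)}N\|b\|_\infty$.
\end{lemma}

\pf The rows with two entries are the edges of a graph on the columns. Along a
spanning forest they express each unknown as plus or minus the unknown at its
root, with an error of at most $N\|b\|_\infty$. Substituting leaves a consistent
integer system in the roots. Its rows have absolute sum at most 3, its right
side is at most $4N\|b\|_\infty$, and all but $s$ rows contain at most one
unknown. An unknown absent from these $s$ rows is determined by a single
equation or may be set to zero. The others, at most $3s$ in number, are bounded
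by Cramer's rule and Hadamard's inequality. \eproof

\begin{lemma}\label{cusp}
There is a moderate $\kappa$ with the following property. Take coordinates at a
cusp point $\xi$ with stabilizer $P$. There is a $P$-equivariant function $z$
from the vertices of $\hat X$ to $\C$ such that $z(v)=p(v)$ for
$v\notin V_\xi$, and $|z(u)-z(v)|\le\kappa$ for every edge $uv$.
\end{lemma}

\pf If two of the horoballs are at distance $\delta$, and $g,g'$ are parabolics
fixing them, then $e^\delta\le|{\rm tr}\,gg'|+2$. For the two ends of an edge we
may, after a translation, take $g,g'$ to be words of length $O(t)$. So these
distances have a moderate bound $D$.

Choose any equivariant $z_0$ that agrees with $p$ off $V_\xi$. Its coboundary
$c$ is a 1-cocycle on $X_P=\hat X/P$. Fix a universal $a>2e$ so large that the
centre of an ideal triangle has altitude greater than 1 whenever its vertices
are points of $\C$ at mutual distances greater than $a$. Call an edge of $X_P$
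{\em long} if it has an end in $V_\xi$ or if $|c|>a$ on it.

For a long edge of the second kind, the geodesic between its cusp points spends
length at least 2 in $H_\xi$. A fixed lift of an edge of $X$ does this in at
most $D/2$ horoballs other than those at its ends. So the number of long edges
is moderate. A triangle with three long edges either has a vertex in $V_\xi$ or
has its centre inside $H_\xi$. The horoballs have disjoint interiors, so $X_P$
has only $O(t)$ such triangles.

Write $c=c'+c''$, where $c'$ is the part on the long edges. Then
$dc'=-dc''$ is bounded by $3a$. By Lemma \ref{linear} there is a cochain $x$ on
the long edges, with moderate values, such that $c'-x$ is a cocycle. This
cocycle has compact support. The boundary of $X_P$ consists of planes and of one
torus whose inclusion is a homotopy equivalence. Hence
$$H^1_c(X_P;\C)\cong H_2(X_P,\partial X_P;\C)=0,$$
and $c'-x=du$ for a finitely supported function $u$.

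For $\zeta\ne\xi$, no edge with both ends in $V_\zeta$ is long. So $u$ is
constant on the image of $V_\zeta$, which is infinite, and therefore vanishes
there. Now $z=z_0-u$ has coboundary $c''+x$, as required. \eproof

\subsection*{Straightening}

We define an equivariant map $f:\hat X\to\H^d$ by placing the vertices and
straightening the simplices. In cases (a) and (c) the vertices of the lifted
tree go to the standard base point, which we call both $o_1$ and $x_1$.

In case (b) choose for each boundary torus a plane meeting the lifted tree, with
cusp point $\xi_i$. Choose also a vertex $w_i\notin V_{\xi_i}$ and
representatives of the orbits in $V_{\xi_i}$, all within $O(t)$ edges of the
tree. In coordinates at $\xi_i$, let $o_i$ and $x_i$ be the points above
$p(w_i)$ at altitudes $1$ and $\eta$. Here $\eta>2$ is a moderate parameter.
Send the representatives to $x_i$. Attach collars
$\partial\hat X\times[0,\infty)$ and extend $f$ over them vertically upwards.

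In coordinates at any cusp point, $f(v)$ has altitude at most $\eta$ and lies
above a point within $O(t\kappa)$ of $z(v)$. Indeed the other horoballs have
diameter at most 1. By Lemma \ref{cusp} the images of the edges therefore have
depth $O(t)$. In the same way each segment $[o_1,go_i]$, for $g$ trivial or a
generator, has depth $O(t)$, with a constant independent of $\eta$. In all three
cases these edges and segments have moderate length, since their ends have
coordinates of moderate degree and height.

Fix $r$ so that every straight simplex lies within $r-2$ of its 1-skeleton.
Equivariantly mark the vertices, and mark points along the edges whose images
are spaced at most 1 apart. For computation we move one representative of each
image by at most $1/2$ to a rational point. The number $N$ of orbits of marked
points is moderate. Put
$$\nu(y)=\#\{g\in G:\ d(y,gy)\le8r\}.$$
At most $N\nu(y)$ marked points lie within $4r$ of $y$.

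\begin{lemma}\label{lift}
Let $J$ be a path from $y$ to $y'$ of length $L$ and depth $O(t)$, along which
$\nu\le\nu_0$. Then some edge path in $\hat X$ of length at most
$2^{O(t)}\nu_0(L+1)$ joins a tetrahedron whose image contains $y$ to one whose
image contains $y'$. In case (b) we assume $\log\eta$ exceeds the depth of $J$
by 2.
\end{lemma}

\pf The map $f$ is proper. It is properly homotopic to a homeomorphism in cases
(a) and (b), and to the projection $\H^2\times S^1\to\H^2$ in case (c). So it is
non-zero on $H^d_c(\H^d)$. Let $U$ be the open 1-neighbourhood of $J$. The
generator of $H^d_c(\H^d)$ comes from $U$, so $f^*:H^d_c(U)\to H^d_c(W)$ is
non-zero for some component $W$ of $f^{-1}(U)$. As this generator can be
supported near any point of $U$, we have $f(W)=U$. The connected set $W$ misses
the collars. It meets only tetrahedra having a marked point within $r+1$ of $J$,
and there are at most $2^{O(t)}\nu_0(L+1)$ of these. \eproof

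Call $g\in G$ {\em accessible} if $o_1$ is joined to $go_1$ by a path of
moderate length and depth $O(t)$. The generators are accessible.

\begin{lemma}\label{height}
In cases (a) and (b) every closed geodesic has length at least $2^{-O(t)}$. In
all cases $\nu$ is moderate at points of depth $O(t)$. An accessible element has
a matrix of moderate height under $\rho$ and, in cases (a) and (b), under every
irreducible candidate.
\end{lemma}

\pf Under any candidate, a word of length $L$ has trace of height at most
$2^{O(t)}L$. If $\lambda$ is an eigenvalue of $g$, then the trace of $g^m$ has
height $2m\,h(\lambda)+O(1)$, where $h$ denotes height. Letting $m\to\infty$
gives the following.
\begin{quote}
$(*)$ If $g^m$ has word length at most $m\theta+$ constant for all $m>0$, then
the eigenvalues of $g$ have height at most $2^{O(t)}\theta$.
\end{quote}

In cases (a) and (b) the volume is $O(t)$. Let $g$ generate the core of a
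Margulis tube, with length $\ell<1$ and radius $R$. The volume of the tube gives
$\ell\sinh^2R=O(t)$. On the boundary of the lifted tube both $\nu$ and the depth
are universally bounded. From a point $y$ there, travel parallel to the axis
through $m$ periods. This path has length $m\ell\cosh R$, and $g^{-m}$ takes its
end into a fixed circle. Only finitely many tetrahedra have images meeting that
circle. So Lemma \ref{lift} and $(*)$ give
$$h(\lambda)\le2^{O(t)}\,\ell\cosh R\le2^{O(t)}\sqrt\ell .$$
By Dobrowolski's theorem \cite{D}, a non-zero algebraic number of degree $q$
that is not a root of unity has height at least $c/q^2$, for an absolute $c>0$.
Since $|\lambda|\ne1$ and $\lambda$ has moderate degree, $\ell\ge2^{-O(t)}$. The
injectivity radius at depth $O(t)$ is therefore at least $2^{-O(t)}$, which
bounds $\nu$.

In case (c) the numbers $2\cos(\pi/\alpha_j)$ have moderate degree, so the
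$\alpha_j$ are moderate. A fundamental domain then has diameter $O(t)$ and area
at least $\pi/21$, which bounds $\nu$.

Finally let $g$ be accessible. Apply Lemma \ref{lift} to $m$ successive
translates of its path. By $(*)$, the trace of $g$ has moderate height. The same
holds for $gu$ when $u$ is a word of length at most 3. Under an irreducible
representation these words span the $2\times2$ matrices, so four such traces
determine the matrix of $g$ by Cramer's rule. \eproof

\subsection*{The Folding Procedure}

Now let $\rho$ be any irreducible candidate. We assume either that $X$ is as in
(a) or (b), or that $X$ is any closed Seifert space over $S^2$ with three
singular fibres and $\rho$ has values in $PSL_2(\R)$. We still call the latter
case (c). In cases (a) and (b) we store an element of $G=\pi$ as the list of its
matrices under all irreducible candidates. One of these is faithful, so we can
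test equality in $\pi$. In case (c) we put $G=\rho(\pi)$ as before.

Define $f$ and the marked points as above. In case (b), discard $\rho$ unless it
maps each peripheral subgroup isomorphically to a lattice of parabolics and
$p(w_i)\ne\xi_i$.

The {\em charts} are the open balls of radius $r$ about the marked points and,
in case (b), the horoballs of altitude greater than $\eta/2$. A chart is
labelled by its marked point or boundary plane in $\hat X$, so different charts
may be equal as sets. We keep a symmetric $G$-invariant record of pairs of
charts that meet, storing one pair from each orbit. At the start we record two
balls that meet if their marked points lie on one tetrahedron. We record a ball
and a horoball that meet if the marked point lies on a tetrahedron touching the
plane.

\begin{defn}
If $(U,V)$ and $(V,W)$ are recorded and $U$ meets $W$, a {\em fold} records
$(U,W)$.
\end{defn}

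A ball paired with a horoball is stored over a fixed fundamental parallelogram.
To fold through the horoball we enumerate the lattice translates of one ball
that meet another. We abandon $\rho$ if two different horoballs become paired.
Folding {\em finishes} when no fold gives a new orbit.

\begin{lemma}\label{fold}
If $\rho$ is geometric, folding finishes and is fast. Whenever folding finishes,
$G$ acts properly on $\H^d$ with finite covolume, the charts cover $\H^d$, and
every pair of charts that meet has been recorded. In particular, in cases (a)
and (b) $\rho$ is then discrete and faithful.
\end{lemma}

\pf For geometric $\rho$, Lemma \ref{height} shows that there are moderately
many orbits of pairs of charts that meet. The elements describing them are
accessible, since each representative marked point is joined to $x_1$ along
$O(t)$ edges. So all the arithmetic is fast, however many folds were used to
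reach an element.

Suppose folding finishes. Glue the charts along their intersections for all
recorded pairs. Because no fold is possible, this gluing is transitive. Two
charts that are not paired have disjoint images. So we obtain a Hausdorff
manifold $Y$ with an equivariant local isometry to $\H^d$. There are finitely
many orbits of pairs, so $G$ acts properly on $Y$.

The map $f$ lifts to $Y$. On a simplex we use the balls of its marked points,
and on a collar we use its horoball. The pairs recorded at the start make these
choices agree. Every chart meets the image, so $Y$ is connected. We claim that
$Q=Y/G$ is complete.

{\bf Case (a):} The induced map $X\to Q$, followed by the map $Q\to X$
classifying the cover $Y$, is the identity on $\pi_1$. As $X$ is aspherical,
$H_3(Q)\ne0$. So $Q$ is closed.

{\bf Case (b):} The induced map from $X$ with its collars to $Q$ is proper. Far
out in a cusp it has degree $\pm1$, because the peripheral subgroup maps
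isomorphically to the lattice. So it is onto, and $Q$ is the union of a compact
set and finitely many complete cusps.

{\bf Case (c):} The surjection $\pi\to G$ factors through the orbifold group of
$Q$. If $Q$ is not closed, this is a free product of cyclic groups. The image of
$\pi$ in it is cyclic or has trivial centre. In the second event it is generated
by two torsion elements whose product is torsion, so it lies in a conjugate of a
factor. Either way $G$ is cyclic, contrary to irreducibility.

Thus $Y$ is complete, and $Y\to\H^d$ is an isometry. Its surjectivity says that
the charts cover, and its injectivity says that charts which meet are paired.
\eproof

Suppose folding has finished for a geometric $\rho$. Let $J$ be the
neighbourhood of radius $O(t)$ of a path from $o_1$ which has moderate length,
has depth $O(t)$, and consists of boundedly many segments. If $\eta$ is large
enough, the balls cover $J\cup[o_1,x_1]$. Those that meet this set are moderate
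in number and are connected through recorded pairs. So we can find them all,
starting from a ball at $x_1$. In particular we find a ball containing each
$o_j$. This gives a fast {\em listing algorithm}, which finds all $g\in G$ with
$go_j\in J$, and all tetrahedra whose images contain a given point of $J$.

\section{Hyperbolic Pieces}

\begin{lemma}\label{hyp}
For hyperbolic $X$ and $X'$, closed or not, there is a fast algorithm which
decides whether they are homeomorphic and lists the maps
$H_1(\partial X)\to H_1(\partial X')$ induced by homeomorphisms. There are
$O(t)$ such maps.
\end{lemma}

\pf Fold each candidate for $X$. By Lemma \ref{fold} some run finishes, and any
that does gives the holonomy up to orientation. The signed number of tetrahedra
over a generic point is the degree $\pm1$ of $f$. If it is $-1$, replace $\rho$
by its complex conjugate. Doing the same for $X'$ gives lattices
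$\Gamma,\Gamma'\subset PSL_2(\C)$. By rigidity we must find the $A$ with
$A\Gamma A^{-1}=\Gamma'$, up to $\Gamma'$. There are $O(t)$ of these, as volumes
of hyperbolic orbifolds are bounded below.

The thick part of $X$ is connected, has intrinsic diameter $O(t)$, and carries
the fundamental group. By Lemma \ref{height} the Margulis tubes have radius
$O(t)$, so $o_1$ is within $O(t)$ of the thick part. Hence $\Gamma$ is generated
by elements moving $o_1$ a distance $O(t)$. List these, and choose two, $g$ and
$h$, which do not commute. Each $A$ can be chosen with $d(Ao_1,o_1')=O(t)$, and
then $AgA^{-1}$ and $AhA^{-1}$ move $o_1'$ a distance $O(t)$. These two elements
determine $A$. So a listing in $\Gamma'$ leaves moderately many possibilities.

Let $A$ be a true conjugator and $u$ a generator of $\Gamma$. The points $o_1'$
and $AuA^{-1}o_1'$ are joined by $A[o_1,uo_1]$ and two segments of length
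$O(t)$. This path has moderate length, and depth $O(t)$ independently of $\eta$.
So the listing algorithm finds $AuA^{-1}$ in $\Gamma'$. Running this test in
both directions accepts exactly the true conjugators.

Finally $Ao_i$ lies on the boundary of a horoball of $\Gamma'$. The cusp tori
have diameter $O(t)$, so some $g'o'_j$ on the same horosphere is within $O(t)$
of it. Listing along $[o_1',Ao_1]\cup A[o_1,o_i]$ finds $g'$ and $j$. Then
$g'^{-1}A$ conjugates the $i$-th peripheral lattice to the $j$-th, and we read
off its matrix. \eproof

\section{Orbifolds}

Let $M$ be closed and irreducible, with no incompressible torus. Then $M$ is
hyperbolic, or fibres over an orbifold $S^2$ with at most three cone points. In
the second case the image of an irreducible representation in $SL_2(\C)$ is
generated, up to sign, by two elements which have finite order and whose product
has finite order. So all its traces are real. Hence $M$ is hyperbolic exactly
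when some irreducible candidate has a non-real trace, and it is enough to test
products of at most three generators. We now assume that $M$ is Seifert fibred,
with base orbifold group $\Delta$.

\subsection*{Finding the Base}

Fold every irreducible candidate in $PSL_2(\R)$. A run that finishes gives a
cocompact Fuchsian quotient $G$ of $\Delta$. As a quotient of a triangle group
it has no splitting, so it is a triangle group. Its cone orders are moderate and
its orbifold has diameter $O(t)$. Listing the elements that move $o_1$ a
distance $O(t)$ gives the cone points, their orders, and so the area.

If $\Delta$ is hyperbolic then the geometric run finishes, and a quotient of
greatest area is $\Delta$ itself. To see this, take a surface subgroup of index
$m$ in $G$. Its first Betti number is $2+m|\chi(G)|$. That of its preimage is at
most $2+m|\chi(\Delta)|$, with equality only for a surface group. So
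$|\chi(G)|\le|\chi(\Delta)|$, and in the case of equality the map is injective
because surface groups are Hopfian.

If no run finishes, $\Delta$ is Euclidean or spherical. Let $\omega$ be a root
of unity of order 3, 4 or 6. For each surjection
$\psi:\pi\to\langle\omega\rangle$ we solve linear equations for an action
$z\mapsto\psi(g)z+u(g)$ on $\C$ with no fixed point, where the
$u(g)\in\Z[\omega]$ are moderate. The image of such an action is an infinite
centreless group, hence a quotient of $\Delta$. So the action exists exactly
when $\Delta$ is Euclidean. Its image is then $\Delta$, whose proper quotients
are finite, and its cone points are read off from the translation lattice.

\subsection*{Seifert Invariants}

\begin{lemma}\label{small}
If $\Delta$ is infinite, there is a fast algorithm to compute the oriented
Seifert invariants of $M$.
\end{lemma}

\pf Let $c_1,c_2,c_3$ be the singular fibres and $c_0,c'$ two regular fibres,
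oriented by orientations of $M$ and the base. Then
$$H_1(M-c')=\langle c_0,c_1,c_2,c_3\mid\alpha_jc_j=c_0\rangle .$$
A section of the fibration shows that the meridian of $c'$ is
$bc_0+\sum\beta_jc_j$, where $(b;\beta_j/\alpha_j)$ are the Seifert invariants
in a fixed sign convention. The relations $\alpha_jc_j=c_0$ are exactly the
usual ambiguity in these invariants. So $(b,\beta_1,\beta_2,\beta_3)$ is a set
of Seifert invariants exactly when $bc_0+\sum\beta_jc_j$ bounds a 2-chain whose
intersection number with $c'$ is 1.

The five fibres are the preimages of five $\Delta$-orbits of points under the
projection from $\hat M$ to $\H^2$ or $\C$. Let $f$ be a straight equivariant
map to this plane, with the vertices of the lifted tree placed generically near
the base point. It is equivariantly homotopic to the projection. Making the
homotopy transverse to the five orbits gives five disjoint cobordisms in
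$M\times I$, from the fibres to the corresponding preimages under $f$. Since
they are disjoint, the condition above is unchanged if the fibres are replaced
by these preimages.

The image of a tetrahedron contains moderately many points of the five orbits,
and we can list them. In the hyperbolic case this is because it lies near its
edges. In the Euclidean case its diameter is moderate. On each tetrahedron $f$
is projective, so the preimages are straight segments. Subdivide $M$ so that
they are edges, and solve the condition by integer linear algebra. \eproof

\subsection*{Elliptic Manifolds}

Suppose finally that $\pi$ is finite. It has a cyclic subgroup of index at most
60. This is the first homology of a cover with $O(t)$ tetrahedra, so $|\pi|$ is
moderate. The group $\pi$ embeds in $U(2)$, and its representations are locally
rigid. So a candidate in $U(2)$ with largest image is faithful, and gives the
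multiplication table of $\pi$.

If $\pi$ is cyclic of order $p$, we compute the Reidemeister torsions at the
non-trivial $p$-th roots of unity. By Franz's lemma \cite{Tu} these determine
the homology classes of the two core circles, up to sign and order. Their
self-linking numbers are $q/p$ and $q'/p$ with $qq'\equiv1\pmod p$, and
determine the oriented lens space.

If $\pi$ is not cyclic, it determines $M$ up to orientation \cite{Sc}. It has
two generators, so isomorphism is tested by trying all their images. A Sylow
2-subgroup is either cyclic of order at least 4, or is quaternionic and acts on
$S^3$ entirely by left or entirely by right multiplications. In both cases all
subgroups of order 4 in $\pi$ give the same oriented cover. This is $L(4,1)$ or
its mirror image, and the linking form tells which. This settles the
orientation.

\section{Recomposition}

We now prove Theorem \ref{main}. By uniqueness of prime decomposition it
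suffices to compare two closed irreducible manifolds $M$ and $M'$. Those without
incompressible tori were dealt with in the last two sections.

\subsection*{Exceptions and Closed Seifert Spaces}

An exceptional manifold is described by one gluing matrix; see
\cite[Section 2.2]{H}. A torus bundle whose monodromy has $|{\rm tr}|>2$ has a
unique incompressible torus. Two of these are compared by a conjugacy test in
$GL_2(\Z)$, which continued fractions do in polynomial time. If $M$ is a union
of two copies of $\K$ in which no fibre slopes match, the torus is again unique,
and we treat it below as a JSJ family. Every other exceptional manifold is
Seifert fibred, with invariants given by the matrix.

If $M$ is toroidal and not exceptional but has no JSJ torus, it is Seifert
fibred. Cut it along an incompressible test torus, which is vertical. Apply
Lemma \ref{seifert} to the pieces, giving a piece $\K$ the fibration that
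matches its neighbour. The singular fibres of $M$ are those of the pieces, the
base is glued from their bases, and the Euler numbers add. Closed Seifert spaces
are then compared by their classification.

\subsection*{Matching the Pieces}

There remain manifolds with a non-empty JSJ family. Call a piece {\em rigid} if
it is hyperbolic or is $\K$. For each homeomorphism type of rigid piece in $M$
or $M'$, fix a model, with a basis for the homology of each boundary torus. A
{\em framing} of a rigid piece is the image of these bases under a homeomorphism
from the model. Lemma \ref{hyp} lists the $O(t)$ framings of a hyperbolic piece.
There are two for $\K$, whose homeomorphisms act on the boundary by $\pm1$.

For each JSJ torus $T$ we define a set of {\em distinguished} bases of
$H_1(T;\Q)$. If $T$ borders a rigid piece, take all bases of $T$ that occur in
framings. Otherwise the fibres $\phi,\phi'$ on its two sides are independent,
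and we take $(\pm\phi,\pm\phi')$ and $(\pm\phi',\pm\phi)$. Give $H_1(T;\Q)$ the
sum of the inner products that make the distinguished bases orthonormal. For a
piece that is not rigid, compute $e$ using classes $s_i$ orthogonal to the
fibres. All of this is preserved by homeomorphisms from $M$ to $M'$.

We record it in a coloured graph.
\begin{itemize}
\item There is a vertex for each piece and for each side of each torus. A side
is joined to its piece and to the opposite side.
\item Each side is joined to a vertex for each distinguished basis. This vertex
is coloured by the orientation of the basis and by the lattice $H_1(T;\Z)$ in
its coordinates. Any two basis vertices of one torus are joined by directed
edges coloured by the change of basis.
\item A rigid piece is coloured by its model and joined to a vertex for each
framing. That vertex is joined to the $i$-th basis of the framing by an edge of
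colour $i$.
\item Any other piece is coloured by its base, its singular fibres and $e$. Its
basis vertices also record the coordinates of the fibre up to sign. If the base
is orientable, the piece is joined to two more vertices, one for each
orientation of the fibres. Each is joined to all the basis vertices of the
piece, by edges coloured by the coordinates of the oriented fibre.
\end{itemize}

A homeomorphism induces an isomorphism of the graphs. Conversely an isomorphism
gives a bijection of pieces and an integral isomorphism on the homology of each
torus, the same from both sides. On a rigid piece it takes a framing to a
framing, so it is realized by a homeomorphism. On any other piece it satisfies
the three conditions of Section 3, so again it is realized. These homeomorphisms
agree on the tori up to isotopy, and so fit together.

The graphs have size polynomial in $t$, once we replace the colours by serial
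numbers. Babai's algorithm \cite{Ba} decides graph isomorphism in
quasipolynomial time. This proves Theorem \ref{main}. \eproof

\section{Enumeration}

To deduce Theorem \ref{table} we turn links into closed manifolds. Let $W$ be
the sister of the figure-eight knot exterior. It is hyperbolic with one cusp,
and $H_1(W)=\Z\oplus\Z/5$, so it does not embed in $S^3$. A homeomorphism of $W$
acts on $H_1(\partial W)$ with finite order and preserves the rational
longitude, so it acts by $\pm1$. Both signs occur, because $W$ is a filling of
the strongly invertible Whitehead link. Fix a basis $(a,b)$ of
$H_1(\partial W)$, suitably oriented, such that the filling $W(b)$ is
hyperbolic.

Given a link $L$, glue a copy of $W$ to each boundary torus of its exterior,
matching meridian and longitude with $a$ and $b$. The closed oriented manifold
$M(L)$ depends only on $L$. It has a triangulation with $O(n)$ tetrahedra. To
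obtain one, add at most $n$ kinks so that the longitudes are the blackboard
ones, triangulate the exterior crossing by crossing as in \cite{HLP}, and attach
the copies of $W$ through collars of linear total size.

The prime summands of $M(L)$ correspond to the non-split parts of $L$. An unknot
gives $W(b)$. A Hopf link gives a manifold whose JSJ pieces are two copies of
$W$. Any other non-split link gives a manifold whose JSJ pieces are the copies
of $W$ and the pieces of its exterior. A homeomorphism takes copies of $W$ to
copies of $W$, so it restricts to a homeomorphism of exteriors preserving
meridians. Hence $M(L)$ and $M(L')$ are homeomorphic exactly when $L$ and $L'$
are isotopic, and Theorem \ref{main} applies. To identify mirror images, run the
test twice.

A connected diagram with at most $n$ crossings can be coded by $O(n)$ bits, so
all such diagrams can be listed in time $2^{O(n)}$. Compare them in pairs, and
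keep from each class a diagram with fewest crossings. The decomposition of
$M(L)$ picks out the split links, the unknot and the Hopf link. Any other link
is composite exactly when some meridian is the slope of an essential annulus in
its exterior, and this is decided by Lemma \ref{annuli}. Removing the unknot and
the split and composite links leaves the table. This proves Theorem
\ref{table}. \eproof

\begin{thebibliography}{DGR}\small
\bibitem[Ba]{Ba} L. Babai, Graph isomorphism in quasipolynomial time, Proc. STOC
2016.
\bibitem[BPR]{BPR} S. Basu, R. Pollack and M.-F. Roy, {\em Algorithms in Real
Algebraic Geometry}, 2nd ed., Springer, 2006.
\bibitem[B]{B} M. Bridgeman, The structure and enumeration of link projections,
arXiv:math/9411211.
\bibitem[Bu]{Bu} B. Burton, A new approach to crushing 3-manifold
triangulations, Discrete Comput. Geom. 52 (2014).
\bibitem[C]{C} J. Conway, An enumeration of knots and links, and some of their
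algebraic properties, in {\em Computational Problems in Abstract Algebra},
Pergamon, 1970.
\bibitem[CL]{CL} A. Coward and M. Lackenby, An upper bound on Reidemeister
moves, Amer. J. Math. 136 (2014).
\bibitem[D]{D} E. Dobrowolski, On a question of Lehmer and the number of
irreducible factors of a polynomial, Acta Arith. 34 (1979).
\bibitem[DGR]{DGR} N. Dunfield, S. Garoufalidis and J. H. Rubinstein, Counting
essential surfaces in 3-manifolds, Invent. Math. 228 (2022).
\bibitem[ES]{ES} C. Ernst and D. Sumners, The growth of the number of prime
knots, Math. Proc. Cambridge Philos. Soc. 102 (1987).
\bibitem[HLP]{HLP} J. Hass, J. Lagarias and N. Pippenger, The computational
complexity of knot and link problems, J. ACM 46 (1999).
\bibitem[H]{H} A. Hatcher, {\em Notes on Basic 3-Manifold Topology}.
\bibitem[J1]{J1} A. Jackson, Minimal triangulation size of Seifert fibered
spaces with boundary, arXiv, 2023.
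\bibitem[J2]{J2} A. Jackson, Recognition of Seifert fibered spaces with boundary
is in NP, Math. Ann. (2025).
\bibitem[JO]{JO} W. Jaco and U. Oertel, An algorithm to decide if a 3-manifold
is a Haken manifold, Topology 23 (1984).
\bibitem[JR]{JR} W. Jaco and J. H. Rubinstein, 0-efficient triangulations of
3-manifolds, J. Differential Geom. 65 (2003).
\bibitem[Ka]{Ka} M. Kapovich, {\em Hyperbolic Manifolds and Discrete Groups},
Birkh\"auser, 2001.
\bibitem[Ku]{Ku} G. Kuperberg, Algorithmic homeomorphism of 3-manifolds as a
corollary of geometrization, Pacific J. Math. 301 (2019).
\bibitem[L1]{L1} M. Lackenby, The efficient certification of knottedness and
Thurston norm, Adv. Math. 387 (2021).
\bibitem[L2]{L2} M. Lackenby, A polynomial upper bound on Reidemeister moves for
each link type, arXiv:2602.09923.
\bibitem[LS]{LS} M. Lackenby and S. Schleimer, Recognising elliptic manifolds,
arXiv, 2022.
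\bibitem[Mn]{Mn} J. Manning, Algorithmic detection and description of hyperbolic
structures on closed 3-manifolds with solvable word problem, Geom. Topol. 6
(2002).
\bibitem[Ma]{Ma} S. Matveev, {\em Algorithmic Topology and Classification of
3-Manifolds}, Springer, 2003.
\bibitem[Sc]{Sc} P. Scott, The geometries of 3-manifolds, Bull. London Math.
Soc. 15 (1983).
\bibitem[S]{S} J. Scull, The homeomorphism problem for hyperbolic manifolds I,
arXiv:2108.00779.
\bibitem[St]{St} J. Stallings, Topology of finite graphs, Invent. Math. 71
(1983).
\bibitem[T]{T} J. Tollefson, Isotopy classes of incompressible surfaces in
irreducible 3-manifolds, Osaka J. Math. 32 (1995), 1087--1111.
\bibitem[Tu]{Tu} V. Turaev, {\em Introduction to Combinatorial Torsions},
Birkh\"auser, 2001.
\bibitem[W]{W} M. White, A diameter bound for closed, hyperbolic 3-manifolds,
arXiv, 2001.
\end{thebibliography}

\end{document}
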